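# The Gibbs states of the one-dimensional log-gas are Gaussian, Airy or Sine

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$ we classify the Gibbs states of the one-dimensional log-gas, with no assumption of stationarity, density, finite energy or moments. Up to affine maps, the nonempty extremal states are the Gaussian $\beta$-ensembles, $\mathrm{Airy}_\beta$ and $\mathrm{Sine}_\beta$. In particular, every solution of the canonical DLR equations is a mixture of dilations of $\mathrm{Sine}_\beta$ and the empty configuration. We also prove the conjecture of Bourgade and Huang that loop equations characterize $\mathrm{Sine}_\beta$ and $\mathrm{Airy}_\beta$ for every real $\beta>0$. As an application we obtain fixed-energy bulk universality, with locally uniform convergence of correlation functions, for potentials that are $C^1$ near the energy and satisfy a Dini condition at that point.

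## 1. Introduction

### 1.1 Previous results

A point process $\gamma$ on $\mathbb R$ satisfies the *canonical DLR equations* if two conditions hold for every $I=(-R,R)$. First, almost surely the limit

$$\omega(t)=\lim_{M\to\infty}\prod_{u\in\gamma\setminus I,\ |u|\le M}|1-t/u|^\beta \tag{1}$$

exists in $(0,\infty)$ for a.e. $t\in I$. Second, given $\gamma\setminus I$ and $\gamma(I)$, the particles in $I$ have density proportional to $\prod_{j<k}|x_j-x_k|^\beta\prod_j\omega(x_j)$.

Dereudre, Hardy, Leblé and Maïda [DHLM] proved that $\mathrm{Sine}_\beta$ is a solution and asked about uniqueness. The best results so far are the following.

- Assiotis [A] proved uniqueness among stationary solutions of finite renormalized energy.
- Assiotis and Suzuki [AS] proved that $\mathrm{Sine}_\beta$ is tail trivial, and hence extremal also among non-stationary Gibbs measures.
- Chabredier and Leblé [CL] proved uniqueness among solutions with $\mathbb E(\gamma(I)-|I|)^2\le C\log^2(2+|I|)$ for all intervals $I$.
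- Bourgade and Huang [BH] proved, for *rational* $\beta$, that $\mathrm{Sine}_\beta$ and $\mathrm{Airy}_\beta$ are the unique solutions of the bulk and edge loop equations. The case of real $\beta$ is their Conjecture 1.13.

Bulk universality for general $\beta$ is known for potentials that are analytic or have several derivatives, under conditions on the equilibrium measure [BEY, Sh, BFG, LSY, CL]. For $\beta=2$, weak local hypotheses suffice [LL].

### 1.2 Definitions

Fix $\beta>0$ and put $\kappa=2/\beta-1$. As in [BH], let $\mathcal H$ be the set of functions

$$s(z)=b+cz+\sum_{x\in\gamma_s}\Big(\frac1{x-z}-\frac{x}{1+x^2}\Big),\qquad b\in\mathbb R,\ c\ge0, \tag{2}$$

where $\gamma_s$ is a multiset of real *particles* with $\sum(1+x^2)^{-1}<\infty$. We use the topology of locally uniform convergence on $\mathbb C\setminus\mathbb R$. The function $s$ records both the particles and the field acting on them from infinity.

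For $x\in\mathbb R^n$ put $s_x(z)=\sum_j(x_j-z)^{-1}$. For $h\in\mathcal H$, let $\zeta_h$ be the entire function with $\zeta_h'/\zeta_h=-h$ and $\zeta_h(\mathrm i)=1$. Set

$$W_h(x)=\prod_{j<k}|x_j-x_k|^\beta\prod_j|\zeta_h(x_j)|^\beta .$$

Given a bounded open interval $I$, write $s=h+s_x$, where $x\in I^n$ lists the particles in $I$ in uniformly random order. We call $(n,h)$ the *exterior data* of $I$.

**Definition.** A law on $\mathcal H$ is a *Gibbs state* if, for every $I$, the conditional law of $x$ given $(n,h)$ has density proportional to $W_h$ on $I^n$.

Let $\mathcal A$ be the algebra of polynomials in the variables $s^{(k)}(w)$, $w\notin\mathbb R$, $k\ge0$. Let $\partial_x$ be the derivative in the position of the particle $x$. Put

$$T(z)=s(z)^2+\kappa s'(z),\qquad D_z=\sum_{x\in\gamma_s}\frac{1}{x-z}\,\partial_x .$$

Thus $D_zs(w)=-\partial_w\frac{s(z)-s(w)}{z-w}$.

**Definition.** Let $Q$ be entire. A law on $\mathcal H$ solves the *loop equations* $\mathrm L(Q)$ if $s(\mathrm i)$ has all moments and

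$$\mathbb E\big[(T(z)-Q(z))F\big]=\tfrac2\beta\,\mathbb E[D_zF],\qquad z\notin\mathbb R,\ F\in\mathcal A .$$

By Cauchy's formula it suffices to take $F=s(w_1)\cdots s(w_k)$. The bulk and edge hierarchies of [BH] are $\mathrm L(-1)$ and $\mathrm L(z)$.

The *elementary states* are the following.

| State | Function $s(z)$ | $Q(z)$ |
|---|---|---|
| $\mathrm{Const}(b)$, $b\in\mathbb R$ | $b$ | $b^2$ |
| $\mathrm{Gauss}(N,c,\tau)$, $N\ge0$, $c>0$, $\tau\in\mathbb R$ | $c(z-\tau)+s_x(z)$ | $c^2(z-\tau)^2+c(\kappa-2N)$ |
| $\mathrm{Airy}(a,\tau)$, $a\ne0$, $\tau\in\mathbb R$ | $a\,s_{\rm Ai}(a(z-\tau))$ | $a^3(z-\tau)$ |
| $\mathrm{Sine}(\rho)$, $\rho>0$ | $\rho\,s_{\rm Si}(\rho z)$ | $-\pi^2\rho^2$ |

In the second row, $x\in\mathbb R^N$ has density proportional to $\prod_{j<k}|x_j-x_k|^\beta e^{-\beta c\sum(x_j-\tau)^2/2}$. The functions $s_{\rm Si}$ and $s_{\rm Ai}$ are the limits in law of

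$$\mathrm{Gauss}\big(N,\tfrac{\pi^2}{2N},0\big)\quad\text{and}\quad\mathrm{Gauss}\big(N,\tfrac12N^{-1/3},-2N^{2/3}\big). \tag{3}$$

We prove below that these limits exist. By [VV] and [RRV], their particles form the unit-intensity $\mathrm{Sine}_\beta$ process and the $\mathrm{Airy}_\beta$ process. We write $\mathrm{Sine}_\beta(\rho)$ for the point process of intensity $\rho$, and let $\mathrm{Sine}_\beta(0)$ be empty.

### 1.3 New results

**Theorem 1.** *For every $\beta>0$, the Gibbs states are exactly the mixtures of elementary states, and the mixing measure is unique. Every elementary state, in particular $\mathrm{Airy}_\beta$, is extremal and tail trivial.*

**Corollary 2.** *A point process satisfies the canonical DLR equations if and only if it is a mixture of the processes $\mathrm{Sine}_\beta(\rho)$, $\rho\in[0,\infty)$.*

**Theorem 3.** *For every $\beta>0$, $\mathrm L(Q)$ has a solution if and only if $Q$ appears in the table. The listed state is the only solution, except that for $Q=b^2>0$ the solutions are the mixtures of $\mathrm{Const}(\pm b)$. In particular, Conjecture 1.13 of [BH] holds.*

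For the application, let $\lambda\in\mathbb R^N$ have a law proportional to $\prod_{j<k}|\lambda_j-\lambda_k|^\beta\prod_jw_N(d\lambda_j)$, where $w_N$ is a measure on $\mathbb R$. Put $L_N=N^{-1}\sum\delta_{\lambda_j}$.

**Theorem 4.** *Suppose that $L_N$ converges weakly in probability to a deterministic probability measure $\sigma$. Suppose that on a fixed open interval around $\lambda_0$:*

- *$w_N(d\lambda)=e^{-\beta NV_N(\lambda)}d\lambda$, where $V_N\in C^1$ and $V_N'$ converges uniformly;*
- *$|V_N'(\lambda)-V_N'(\lambda_0)|\le\vartheta(|\lambda-\lambda_0|)$, where $\vartheta$ is nondecreasing and $\int_0^1\vartheta(t)\,dt/t<\infty$.*

*Then $\rho=\lim_{\eta\downarrow0}\frac1\pi\int\frac{\eta\,\sigma(d\lambda)}{(\lambda-\lambda_0)^2+\eta^2}$ exists in $[0,\infty)$, and $\sum_j\delta_{N(\lambda_j-\lambda_0)}$ converges in law to $\mathrm{Sine}_\beta(\rho)$. All correlation functions converge locally uniformly.*

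By [AGZ, Theorem 2.6.1], this covers every continuous $V$ with $V(\lambda)/\log|\lambda|\to\infty$ that is $C^{1,\alpha}$ near $\lambda_0$ for some $\alpha>0$. There is no one-cut or off-criticality condition.

**Corollary 5.** *Let $(u_k)_{k\in\mathbb Z}$ be a deterministic increasing sequence such that $u_k/k\to1$ and $\sum_{0<|u_k|\le M}1/u_k$ converges as $M\to\infty$. Put $N\sim2R$ particles in $(-R,R)$ with the conditional law defined by (1). As $R\to\infty$, they converge in law to $\mathrm{Sine}_\beta(1)$, and their correlation functions converge locally uniformly.*

For $\beta=2$ this is due to Kuijlaars and Miña-Díaz [KM]. For general $\beta$, convergence of the conditional correlation functions is conjectured in [A, §1.1].

### 1.4 Method

The main new step is a Liouville theorem (§3). In any Gibbs state, the Cauchy integral of $T$ over a large circle converges to a polynomial of degree at most two. Conditionally on this polynomial the loop equations hold, and all moments are automatically finite. Uniqueness then follows from monotonicity at the edge and from convexity in the bulk.

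Several ideas come from earlier work. The moment estimate of Lemma 8 is the method of Bourgade, Mody and Pain [BMP], also used in [BH]. Proposition 10 is close to the equivalence with the BBGKY hierarchy in [BH]. The proof of stationarity is an infinitesimal version of the Fröhlich–Pfister argument [FP] used in [AS, CL]. The bulk coupling follows Funaki and Spohn [FS], and the comparison of gaps through convexity appears in [EHL, A].

## 2. Preliminaries

We write $\eta=|\operatorname{Im}z|$, $K=1+|s(\mathrm i)|$, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. From (2),

$$|s(z)|\le\frac{3(1+|z|^2)}{\eta}|s(\mathrm i)|,\qquad |s'(z)|\le c+\sum_{x\in\gamma_s}\frac1{|x-z|^2}=\frac{|\operatorname{Im}s(z)|}{\eta}. \tag{4}$$

By the standard theory of Herglotz functions, the sets $\{K\le M\}$ are compact, $s\mapsto\gamma_s$ is vaguely continuous, and $c=\lim_{\eta\to\infty}s(\mathrm i\eta)/(\mathrm i\eta)$.

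For $f\in C_c^\infty(I)$, write $s=h+s_x$ as above and define

$$D_f=\sum_jf(x_j)\partial_{x_j},\qquad A_f=\sum_jf'(x_j)+\beta\sum_{j<k}\frac{f(x_j)-f(x_k)}{x_j-x_k}-\beta\sum_jf(x_j)h(x_j).$$

Difference quotients are extended continuously to the diagonal. Neither expression depends on $I$.

Let $\tilde f\in C_c^\infty(\mathbb C)$ extend $f$, with $\bar\partial\tilde f=O(\eta^2)$. Put $\langle f,g\rangle=\frac1\pi\int\bar\partial\tilde f(z)g(z)\,d^2z$. If $g$ is holomorphic near $\operatorname{supp}\tilde f$, the Cauchy–Pompeiu formula gives $\langle f,g\rangle=0$ and $\langle f,g/(t-\cdot)\rangle=f(t)g(t)$ for real $t$. Expanding $T=(h+s_x)^2+\kappa(h+s_x)'$ in partial fractions gives

$$\langle f,s\rangle=\gamma_s(f):=\sum_{x\in\gamma_s} f(x),\qquad\langle f,T\rangle=-\tfrac2\beta A_f. \tag{5}$$

In particular $|A_f|\le C_fK^2$.

**Lemma 6.** *Let $d_h(t)=\min(1,\operatorname{dist}(t,\gamma_h))$. For real $|t|\le M$,*

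$$|\zeta_h(t)|\le e^{C_M|h(\mathrm i)|}d_h(t),\qquad\int_0^1\log|\zeta_h(t)|\,dt\ge-C|h(\mathrm i)|.$$

*The map $h\mapsto\zeta_h$ is continuous for locally uniform convergence on $\mathbb C$.*

*Proof.* By (4), $\big|\log|\zeta_h(t+\mathrm i)|\big|\le C_M|h(\mathrm i)|$. Also

$$\log\frac{|\zeta_h(t+\mathrm i)|}{|\zeta_h(t)|}=\int_0^1\operatorname{Im}h(t+\mathrm iy)\,dy=\frac c2+\frac12\sum_{u\in\gamma_h}\log\big(1+(t-u)^{-2}\big).$$

This is at least $\log(1/d_h(t))$, and its integral over $[0,1]$ is at most $C\operatorname{Im}h(\mathrm i)$. Both bounds follow.

Since $|\zeta_h(t+\mathrm iy)|$ is even in $y$ and increases with $|y|$, the functions $\zeta_h$ are locally bounded in terms of $|h(\mathrm i)|$. Continuity follows from Vitali's theorem. ∎

Let $\mathsf C_n$ be the measure defined by $\mathsf C_n(G)=\mathbb E\sum_xG(x,s-s_x)$, where the sum runs over increasing $n$-tuples of particles. Put $U=\{0<x_1<\dots<x_n<1\}$ and $Z_h=\int_UW_h$.

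**Lemma 7 (resampling).** *In a Gibbs state,*

$$\mathsf C_n(dx,dh)=W_h(x)\,dx\;Z_h^{-1}\mathsf C_n(U\times dh). \tag{6}$$

*Let $B$ be a Borel set such that each $s$ has at most one representation $s=h+s_x$ with $x$ increasing and $(x,h)\in B$. On the event that there is one, $W_h\mathbf 1_B(\cdot,h)$ is a.s. integrable and is proportional to the conditional density of $x$ given $h$.*

*Proof.* Take $I\supset(0,1)$ and condition on its exterior data $(N,g)$. Split the $N$ particles uniformly at random into an $n$-tuple $x$ and the rest $x'$. With $h=g+s_{x'}$, the weight $W_g(x,x')$ equals $W_h(x)$ times a factor independent of $x$. So on $I^n$ we have $\mathsf C_n=W_h(x)dx\,\mathsf M(dh)$ for a $\sigma$-finite measure $\mathsf M$. Integrating over $U$ identifies $\mathsf M$, and letting $I\uparrow\mathbb R$ gives (6). The restriction of $\mathsf C_n$ to $B$ is the law of $(x,h)$ on the stated event. ∎

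**Lemma 8.** *Assume $\mathrm L(Q)$ and let $\operatorname{Im}z>0$. Let $m^2=Q(z)$ with $\operatorname{Im}m\ge0$, and write $s=s(z)$, $P=s^2-m^2$. For even $p$,*

$$\|P\|_p^2\le Cp\,\frac{\|s\|_p\|\operatorname{Im}s\|_p}{\eta^2},\qquad\|s\|_p\le|m|+\frac{C\sqrt p}\eta, \tag{7}$$

$$\|\operatorname{Im}s-\operatorname{Im}m\|_p\le C_p/\eta, \tag{8}$$

$$\|\operatorname{Im}s\|_p\le2\operatorname{Im}m+\frac{C_p}{|m|\eta^2}\qquad\text{if }\eta|m|\ge1. \tag{9}$$

*The constants do not depend on $Q$. In particular $\mathbb Ee^{tK}<\infty$ for all $t$.*

*Proof.* Take $F=P^{p/2-1}\bar P^{p/2}$. By (4), both $|D_zs(z)|$ and $|D_zs(\bar z)|$ are at most $\operatorname{Im}s/\eta^2$. Hence

$$\mathbb E|P|^p\le\frac{|\kappa|}\eta\mathbb E\big[|P|^{p-1}\operatorname{Im}s\big]+\frac{4p}{\beta\eta^2}\mathbb E\big[|P|^{p-2}|s|\operatorname{Im}s\big].$$

Hölder's inequality gives the first bound in (7). The second follows from $\|s\|_p^2\le|m|^2+\|P\|_p$.

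Put $\Lambda=\min|s\pm m|$. Then

$$|\operatorname{Im}s-\operatorname{Im}m|\le\Lambda\le\min\big(|P|/|m|,\ |s|+|m|\big).$$

Using the first bound when $\eta|m|\ge1$ and the second otherwise gives (8). When $\eta|m|\ge1$, the first bound also gives

$$\|\operatorname{Im}s\|_p\le\operatorname{Im}m+C_p\Big(\frac{\|\operatorname{Im}s\|_p}{|m|\eta^2}\Big)^{1/2},$$

which implies (9). ∎

## 3. A Liouville theorem for Gibbs states

**Proposition 9.** *Every Gibbs state is a mixture of solutions of $\mathrm L(Q)$, where $Q$ ranges over real polynomials of degree at most two.*

*Proof.* **Step 1: the Cauchy integral of $T$.** Fix $\chi\in C_c^\infty(\mathbb C)$ that equals $1$ on the unit disc, is real on $\mathbb R$, and satisfies $\bar\partial\chi=O(\eta^2)$. Put $\chi_R=\chi(\cdot/R)$ and

$$f_{z,R}(t)=\frac{\chi_R(t)}{t-z},\qquad Q_R(z)=\frac1\pi\int\frac{\bar\partial\chi_R(w)\,T(w)}{z-w}\,d^2w\qquad(|z|\le R/2).$$

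For nonreal $z$, extend $f_{z,R}$ by $(\chi_R-\phi)(w)/(w-z)$, where $\phi$ equals $1$ near $z$ and is supported off $\mathbb R$. Then (5) gives

$$T(z)-Q_R(z)=-\tfrac2\beta A_{f_{z,R}}. \tag{10}$$

On the support of the integrand, $R\le|w|\le CR$ and

$$|\bar\partial\chi_R(w)|\le C|\operatorname{Im}w|^2R^{-3},\qquad |T(w)|\le CK^2R^4|\operatorname{Im}w|^{-2}.$$

So $Q_R$ is holomorphic and $|Q_R|\le CK^2R^2$ on $|z|\le R/2$. Let $q_R$ be its second-order Taylor polynomial at $0$. By Cauchy's estimate,

$$|Q_R(z)-q_R(z)|\le CK^2|z|^3/R\qquad(|z|\le R/4). \tag{11}$$

**Step 2: convergence.** Let $\theta=\exp(-\epsilon|s(\mathrm i)|^2)$ with $\epsilon>0$. Integration by parts in the conditional law gives

$$\mathbb E[D_fG+A_fG]=0 \tag{12}$$

whenever $G$ is smooth in the particle positions and $D_fG$, $A_fG$ are bounded. The factor $\theta$ ensures boundedness in each use below.

For real $f$, direct differentiation gives $D_fA_f=A_{ff'}-\mathcal E(f)$, where

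$$\mathcal E(f)=\sum_xf'(x)^2+\frac\beta2\sum_{x\ne y}\Big(\frac{f(x)-f(y)}{x-y}\Big)^2+\beta c\sum_xf(x)^2$$

and the sums run over all particles. Apply (12) to the pairs $(f,\theta^2A_f)$ and $(ff',\theta^2)$. This yields

$$\mathbb E[\theta^2A_f^2]=\mathbb E\big[\theta^2\mathcal E(f)+D_{ff'}(\theta^2)-2\theta A_fD_f\theta\big].$$

By Cauchy–Schwarz,

$$\mathbb E[\theta^2A_f^2]\le\mathbb E\big[2\theta^2\mathcal E(f)+2|D_{ff'}(\theta^2)|+4(D_f\theta)^2\big]. \tag{13}$$

Fix $z\notin\mathbb R$. Let $f$ be the real or imaginary part of $f_{z,R'}-f_{z,R}$, with $R'\ge R$. Then $f$ vanishes on $[-R,R]$ and near infinity, and $|f'(t)|\le C/(1+t^2)$ uniformly in $R,R'$. So $f$ is uniformly Lipschitz on the circle $\mathbb R\cup\{\infty\}$ in the chordal metric. That is,

$$\Big(\frac{f(x)-f(y)}{x-y}\Big)^2\le\frac C{(1+x^2)(1+y^2)},\qquad f(x)^2\le\frac C{1+x^2}.$$

Put $\delta_R=\sum_{|x|>R}(1+x^2)^{-1}$. Then $\delta_R\le K$, and $\delta_R\to0$ for every $s\in\mathcal H$. The last display gives

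$$\mathcal E(f)\le CK\delta_R,\qquad |D_f\theta|+|D_{ff'}\theta|\le C\theta K\delta_R .$$

By (13) and dominated convergence, $\theta A_{f_{z,R}}$ is Cauchy in $L^2$ as $R\to\infty$.

By (10) and (11), $\theta Q_R(z)$ and $\theta q_R(z)$ have a common $L^2$ limit. Interpolation at three points shows that the coefficients of $q_R$ converge in probability to those of a random polynomial $Q$ of degree at most two. It is real because $Q_R(\bar z)=\overline{Q_R(z)}$, by (10).

**Step 3: we may assume that $Q$ is deterministic.** Let $\hat s$ be obtained from $s$ by resampling the particles in an interval $I$. The number of particles is unchanged, so $\hat s(w)-s(w)=O(|w|^{-2})$ at infinity. By (4), $T$ changes by $O(1/|\operatorname{Im}w|)$ on $R\le|w|\le CR$. Hence $Q_R$ changes by $O(1/R)$, and $Q$ is a.s. the same for $s$ and $\hat s$.

These two functions are conditionally i.i.d. given the exterior data. So $Q$ is a.s. a function of the exterior data of $I$. Applying this to the intervals $(-k,k)$, $k\in\mathbb N$, shows that almost every conditional law given $Q$ is a Gibbs state. Under it, a subsequence of $q_R$ converges a.s. to the now deterministic $Q$. We work with such a conditional law, to which Step 2 also applies.

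**Step 4: moments.** Apply (12) to $(f_{z,R},\theta F)$ with $F\in\mathcal A$. Let $R\to\infty$, using Step 2 with $\epsilon/2$. We obtain

$$\mathbb E[(T(z)-Q(z))\theta F]=\tfrac2\beta\mathbb E[D_z(\theta F)]. \tag{14}$$

Put $y=|s(\mathrm i)|^2$, and take $z=\mathrm i$ and $F=s(-\mathrm i)^2y^k$. By (4), $|s'(\mathrm i)|$ and $|D_{\mathrm i}s(\pm\mathrm i)|$ are at most $\sqrt y$. Therefore

$$\mathbb E[\theta y^{k+2}]\le C_k\,\mathbb E\big[\theta(y^{k+3/2}+y^{k+1})\big]+\frac{4\epsilon}\beta\mathbb E[\theta y^{k+2}].$$

For $\epsilon\le\beta/8$, Young's inequality bounds $\mathbb E[\theta y^{k+2}]$ uniformly in $\epsilon$. So $s(\mathrm i)$ has all moments. Letting $\epsilon\downarrow0$ in (14) gives $\mathrm L(Q)$. ∎

## 4. Loop equations imply the Gibbs property

**Proposition 10.** *Every solution of $\mathrm L(Q)$ is a Gibbs state.*

*Proof.* Fix $I$ and $f\in C_c^\infty(I)$. Pair the loop equation for $F=\prod s(w_j)$ with $f$ in the variable $z$, and with other test functions in some of the variables $w_j$. The bounds (4) justify Fubini's theorem. By (5), identity (12) holds for every polynomial $G$ in the variables $s(w)$ and $\gamma_s(g)$, $g\in C_c^\infty(I)$. By the exponential moments of Lemma 8, we may also multiply $G$ by $e^{\mathrm i\ell}$, where $\ell$ is any linear combination of these variables.

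Choose $\phi_k\in C_c^\infty(I)$ increasing to $\mathbf 1_I$ and equal to $1$ near $\operatorname{supp}f$. The variables $\gamma_s(\phi_k)$ and $s(w)-\gamma_s(\phi_k/(\cdot-w))$ are annihilated by $D_f$, and they converge to $n$ and $h(w)$. Dominated convergence and uniqueness of Fourier transforms give

$$\mathbb E[D_f\Phi+A_f\Phi\mid n,h]=0$$

for every polynomial $\Phi$ in the variables $\gamma_s(g)$.

Let $\nu$ be the conditional law of $x\in I^n$. We have shown that

$$\int\Big(\operatorname{div}Y+\beta\sum_{j<k}\frac{Y_j-Y_k}{x_j-x_k}-\beta\sum_jh(x_j)Y_j\Big)d\nu=0 \tag{15}$$

for vector fields $Y_j=f(x_j)\Phi(x)$.

Now consider fields $Y_j=v(x_j;(x_k)_{k\ne j})$, where $v\in C_c^\infty(I^n)$ is symmetric in its last $n-1$ arguments. If $v$ is a symmetrized tensor product, inclusion–exclusion writes $Y$ as a linear combination of the previous fields. Such $v$ span a dense set. The integrand in (15) is bounded by a constant times $\|v\|_{C^1}$ for a fixed compact support. So for a.e. $(n,h)$, (15) holds for all these fields.

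We first exclude multiple points. Let $\phi\ge0$ be symmetric and in $C_c^\infty(I^n)$, and take

$$Y_j=\phi(x)\sum_k\epsilon\tanh\frac{x_j-x_k}\epsilon .$$

The difference quotients in (15) are nonnegative, and the last sum is $O(\epsilon)$. The divergence is $\phi\sum_{j\ne k}\cosh^{-2}((x_j-x_k)/\epsilon)+O(\epsilon)$. Letting $\epsilon\to0$ shows that $\nu$ gives no mass to the diagonals.

Off the diagonals, (15) reads $\int W_h^{-1}\operatorname{div}(W_hY)\,d\nu=0$. On the chamber $x_1<\dots<x_n$, the field $Y$ can be any smooth compactly supported field. So $\nu/W_h$ has zero distributional gradient there, and is constant. ∎

## 5. Solving the loop equations: first reductions

Assume $\mathrm L(Q)$. Then $Q=\mathbb ET$, so the Cauchy–Pompeiu formula gives $Q=\mathbb EQ_R=O(R^2)$ on $|z|\le R/2$. Hence $Q$ is a real polynomial of degree at most two.

**The case $Q=b^2\ge0$.** By (8), the quantity

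$$\eta\operatorname{Im}s(\mathrm i\eta)=c\eta^2+\sum_x\frac{\eta^2}{x^2+\eta^2}$$

is bounded in $L^2$. So $c=0$ and the number $N$ of particles is finite. Removing all particles leaves a constant $h$, and $W_h$ is not integrable on $\mathbb R^N$ for $N\ge1$. Proposition 10 and Lemma 7 force $N=0$. Thus $s$ is a real constant, and (7) gives $s^2=b^2$.

**The case $Q=\alpha(z-\tau)^2+\alpha'$ with $\alpha\ne0$.** By (7), $\|s(\mathrm i\eta)^2-Q(\mathrm i\eta)\|_2\le C$ for $\eta\ge1$. So $\alpha=c^2>0$. Since $|s-m|\le|P|/\operatorname{Im}m$, for large $\eta$ we get

$$\|s(\mathrm i\eta)-c(\mathrm i\eta-\tau)\|_2\le C/\eta .$$

As before $N<\infty$, and $s=c(z-\tau)+s_x$. By Lemma 7, the conditional law given $N$ is $\mathrm{Gauss}(N,c,\tau)$.

Integration by parts with $f(t)=1/(t-z)$ shows that $\mathrm{Gauss}(N,c,\tau)$ solves $\mathrm L(Q^{(N)})$, where $Q^{(N)}$ is the polynomial in the table. Subtracting the two equations gives $\mathbb E[(Q^{(N)}(z)-Q(z))F]=0$ for $F\in\mathcal A$. With $F=T(\bar z)-Q(\bar z)$ this becomes $\mathbb E|Q^{(N)}(z)-Q(z)|^2=0$. So $N$ is deterministic and $Q=Q^{(N)}$.

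**The remaining cases.** The map $s\mapsto a\,s(a(\cdot-\tau))$ turns $Q$ into $a^2Q(a(\cdot-\tau))$. It therefore suffices to treat two cases:

- *bulk:* $Q=-\pi^2$, $m=\mathrm i\pi$, $\varrho(t)=1$;
- *edge:* $Q=z$, $m=\sqrt z$, $\varrho(t)=\pi^{-1}\sqrt{\max(-t,0)}$.

Here $m$ is defined on the upper half-plane and extended by $m(\bar z)=\overline{m(z)}$.

**Lemma 11.** *In both cases $c=0$. For all $p<\infty$, $L\ge2$ and intervals $I\subset[-L,L]$,*

$$\|s(z)-m(z)\|_p\le\frac{C_p}\eta,\qquad\Big\|\gamma_s(I)-\int_I\varrho\Big\|_p\le C_p\log L .$$

*Proof.* For holomorphic $g$,

$$g'(z)=\frac{\mathrm i}{\pi r}\int_0^{2\pi}\operatorname{Im}g(z+re^{\mathrm it})e^{-\mathrm it}dt .$$

With $g=s-m$ and $r=\eta/2$, (8) gives $\|(s-m)'(z)\|_p\le C_p/\eta^2$. Also $\|s-m\|_p\le\|P\|_p/\operatorname{Im}m\to0$ along vertical lines. Integrating from $\mathrm i\infty$ gives the first bound, which implies $c=0$.

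Call $f$ a *bump* if, for some $\ell>0$, it is supported in an interval of length $\ell$ and $|f''|\le C\ell^{-2}$. Its extension $\tilde f(t+\mathrm iy)=(f(t)+\mathrm iyf'(t))\chi(y/\ell)$ satisfies $|\bar\partial\tilde f|\le C|y|/\ell^2$, on a set of area $O(\ell^2)$. Pairing with $s-m$ gives

$$\Big\|\gamma_s(f)-\int f\varrho\Big\|_p\le C_p .$$

Sandwich $\mathbf 1_I$ between two smooth functions that differ from it only within distance $1/L$ of the endpoints. This changes the $\varrho$-integral by $O(1)$. Telescoping over dyadic scales between $1/L$ and $L$ writes each function as a sum of $O(\log L)$ bumps. ∎

## 6. Uniqueness at the edge

Let $s$ solve $\mathrm L(z)$. By (9), $\|\operatorname{Im}s(t+\mathrm i)\|_4\le Ct^{-1/2}$ for $t\ge1$. So $[t,t+1]$ contains a particle with probability $O(t^{-2})$, and there is a.s. a largest particle. The particles are distinct by Proposition 10. Label them $x_1>x_2>\cdots$.

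Put $t_k=(3\pi k/2)^{2/3}$. Lemma 11 and Borel–Cantelli give $\gamma_s([-t_k,\infty))=k+O(k^{1/6})$ a.s. Hence

$$x_k+t_k\to0\quad\text{a.s.} \tag{16}$$

Consider

$$s_*(z)=s(z)-\sum_k\Big(\frac1{x_k-z}-\frac1{-t_k-z}\Big).$$

The series converges absolutely and tends to $0$ as $z\to\mathrm i\infty$. So $s_*$ has the form (2) with particles $-t_k$, and $s_*(2^j\mathrm i)-m(2^j\mathrm i)\to0$ a.s. Two such functions differ by an affine function tending to zero, so they are equal. Thus $s_*$ is one deterministic function, common to all solutions. In particular, the particles determine $s$.

Let $s,\tilde s$ be independent samples of two solutions. Let $h,\tilde h$ be obtained by removing their top $n$ particles. By Lemma 7, the conditional law $\nu_h$ of the top $n$ particles has density proportional to $W_h$ on $\{y_1>\dots>y_n>x_{n+1}\}$.

Put $\delta=\delta_n=\sup_{k>n}|x_k-\tilde x_k|$. The representation above and $c=0$ give, for $t>x_{n+1}$,

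$$h(t)-\tilde h(t+\delta)=\sum_{k>n}\Big(\frac1{x_k-t}-\frac1{\tilde x_k-\delta-t}\Big)\le0 .$$

Therefore $\mathbf 1_{\{t>x_{n+1}\}}|\zeta_h(t)/\zeta_{\tilde h}(t+\delta)|^\beta$ is nondecreasing in $t$. So $\nu_h$ has a coordinatewise nondecreasing density with respect to the translate of $\nu_{\tilde h}$ by $-\delta$.

The density $q$ of this translate is a product of one-variable factors and of the factors $(y_j-y_k)_+^\beta$, $j<k$. Each of the latter is a log-concave function of a difference, so $q(y\vee y')q(y\wedge y')\ge q(y)q(y')$. By the FKG inequality for densities [KR], nondecreasing functions are positively correlated under $q$. Hence $\nu_h$ stochastically dominates the translate.

Let $\Phi$ be a bounded, nondecreasing Lipschitz function of finitely many top particles. For large $n$,

$$\nu_h(\Phi)\ge\nu_{\tilde h}(\Phi)-C_\Phi\min(\delta_n,1).$$

Take expectations and let $n\to\infty$. By (16), $\mathbb E\Phi(x)\ge\mathbb E\Phi(\tilde x)$. By symmetry equality holds. Such functions determine the law, so the two solutions coincide. ∎

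## 7. Uniqueness in the bulk

Let $s$ solve $\mathrm L(-\pi^2)$.

### 7.1 Stationarity

By (7), the variables $X_\eta=-\frac{\beta}2\mathrm i\eta\,(T(\mathrm i\eta)+\pi^2)$, $\eta\ge1$, are bounded in $L^2$. Put $D=\sum_x\partial_x$. Since $c=0$, we have $Ds(w)=-s'(w)$. For $F\in\mathcal A$, dominated convergence gives

$$\mathbb E[X_\eta F]=\mathbb E\sum_x\frac{-\mathrm i\eta}{x-\mathrm i\eta}\partial_xF\longrightarrow\mathbb E[DF].$$

So any weak $L^2$ limit point $X$ of $X_\eta$ satisfies $\mathbb E[XF]=\mathbb E[DF]$.

Now $\mathbb E[DT(w)]=-\partial_w\mathbb ET(w)=0$. Taking $F=\bar X_\eta$ shows that $X$ is orthogonal to every $X_\eta$, so $X=0$. Thus $\mathbb E[DF]=0$ on $\mathcal A$, and $\mathbb E\prod_js(w_j+t)$ does not depend on $t\in\mathbb R$. By Lemma 8 these moments determine the law. Hence the law is stationary, and its intensity is $1$ by Lemma 11.

### 7.2 Positions and forces

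Label the particles increasingly, with $x_{-1}<0\le x_0$, and put $e_j=x_j-j$. If $|e_j|>t$, then one of the half-open intervals between $0$ and $j\pm t$ has particle count differing from its length by at least $t$. Lemma 11 and Markov's inequality with a high exponent give

$$\|e_j\|_p\le C_p\log(2+|j|). \tag{17}$$

In particular $e_j=O(|j|^{1/2})$ a.s. So the series

$$-\pi\cot\pi z+\sum_j\Big(\frac1{x_j-z}-\frac1{j-z}\Big)$$

converges absolutely and tends to $\mathrm i\pi$ as $z\to\mathrm i\infty$. It differs from $s$ by an affine function, which vanishes by Lemma 11. Thus

$$s(z)=\lim_{M\to\infty}\sum_{|j|\le M}\frac1{x_j-z}=\lim_{M\to\infty}\sum_{|x_j|\le M}\frac1{x_j-z}. \tag{18}$$

Let $d_j=\min(1,x_{j+1}-x_j,x_j-x_{j-1})$ and $r_0=1+\beta/2$. Since $\beta-r_0>-1$, Lemma 6 and Jensen's inequality give

$$\frac{\int_0^1d_h^{-r_0}|\zeta_h|^\beta}{\int_0^1|\zeta_h|^\beta}\le Ce^{C|h(\mathrm i)|}.$$

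By (6) with $n=1$ and Lemma 8, $\mathbb E\sum_{x_j\in(0,1)}d_j^{-r_0}<\infty$.

By stationarity, $\Sigma_j=\sum_kd_k^{-r_0}/(1+(x_k-j)^2)$ has finite expectation independent of $j$. Clearly $d_j^{-1}\le(1+e_j^2)\Sigma_j^{1/r_0}$. For $j\ne k$ define

$$\alpha_{jk}=\frac1{x_j-x_k}-\frac1{j-k}.$$

Since $|j-k|\le|x_j-x_k|+|e_j-e_k|$, we have

$$|\alpha_{jk}|\le\frac{|e_j-e_k|\,(1+|e_j-e_k|/d_j)}{(j-k)^2}.$$

With $r=1+\beta/4$, Hölder's inequality and (17) give

$$\|\alpha_{jk}\|_r\le C\,\frac{\log^4(2+|j|+|k|)}{(j-k)^2}. \tag{19}$$

### 7.3 A coupling

Fix $n\ge2$. Let $\mathbf x=(x_1,\dots,x_n)$ and $h=s-s_{\mathbf x}$. Apply Lemma 7 with the condition that $\mathbf x$ lies between the first two nonnegative particles of $h$. It shows that the conditional density $q_h$ of $\mathbf x$ is proportional to $W_h$ on $\{x_0<y_1<\dots<y_n<x_{n+1}\}$.

This density has compact support and vanishes on the boundary of that set. Hence $q_h\in W^{1,1}(\mathbb R^n)$ and $\nabla q_h=\mathbf b\,q_h$. By (18) and (19),

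$$\mathbf b_j=\beta\sum_{k\in\mathbb Z\setminus\{j\}}\alpha_{jk}\in L^r .$$

Let tildes refer to a second solution.

**Lemma 12.** *There is a coupling of $s$ and $\tilde s$ with $\mathbb E[(\mathbf x-\tilde{\mathbf x})\cdot(\mathbf b-\tilde{\mathbf b})]\ge-1$.*

*Proof.* Let $\mathbf x^\epsilon=\mathbf x+\epsilon\mathbf g$, where $\mathbf g$ is an independent standard Gaussian vector. Let $\mathbf b_h^\epsilon$ be the logarithmic gradient of the density of $\mathbf x^\epsilon$ given $h$. Its derivative is $\epsilon^{-4}\operatorname{Cov}(\mathbf x\mid h,\mathbf x^\epsilon)-\epsilon^{-2}\mathrm{Id}$. Since $q_h$ has compact support, $\mathbf b_h^\epsilon$ is globally Lipschitz.

Moreover, $\mathbf b_h^\epsilon(\mathbf x^\epsilon)=\mathbb E[\mathbf b\mid h,\mathbf x^\epsilon]$, and this tends to $\mathbf b$ in $L^r$ as $\epsilon\to0$. To see this, approximate $\mathbf b$ in $L^r$ by bounded functions of $(h,\mathbf x)$ that are Lipschitz in $\mathbf x$.

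Sample $(h,\mathbf x^\epsilon)$ and $(\tilde h,\tilde{\mathbf x}^\epsilon)$ independently. Starting from these points, run

$$d\mathbf y=\mathbf b_h^\epsilon(\mathbf y)\,dt+\sqrt2\,d\mathsf B,\qquad d\tilde{\mathbf y}=\mathbf b_{\tilde h}^\epsilon(\tilde{\mathbf y})\,dt+\sqrt2\,d\mathsf B$$

with the same Brownian motion $\mathsf B$. Each diffusion is stationary given its exterior function. The noise cancels in the difference, so

$$2\int_0^{t}\mathbb E\big[(\mathbf y-\tilde{\mathbf y})\cdot(\mathbf b_h^\epsilon(\mathbf y)-\mathbf b_{\tilde h}^\epsilon(\tilde{\mathbf y}))\big]\,dt'\ge-\mathbb E|\mathbf y_0-\tilde{\mathbf y}_0|^2$$

for all $t$. Hence at some deterministic time the integrand is at least $-1/2$.

Use the state at that time as a coupling of $(h,\mathbf x^\epsilon)$ and $(\tilde h,\tilde{\mathbf x}^\epsilon)$. Then sample $\mathbf x$ and $\tilde{\mathbf x}$ from their conditional laws. By Hölder's inequality and (17), removing the smoothing changes the expectation by $o(1)$ as $\epsilon\to0$, uniformly over couplings. Take $\epsilon$ small. ∎

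### 7.4 Conclusion

Use this coupling and put $u_j=x_j-\tilde x_j$. Then

$$\alpha_{jk}-\tilde\alpha_{jk}=-\frac{u_j-u_k}{(x_j-x_k)(\tilde x_j-\tilde x_k)},$$

which is antisymmetric in $j,k$. Lemma 12 therefore gives

$$\mathbb E\sum_{1\le j<k\le n}\frac{(u_j-u_k)^2}{(x_j-x_k)(\tilde x_j-\tilde x_k)}\le\frac1\beta+\sum_{j=1}^n\sum_{k\notin[1,n]}\mathbb E|u_j(\alpha_{jk}-\tilde\alpha_{jk})|\le C\log^6n .$$

The last step uses (17), (19) and Hölder's inequality.

All terms on the left are nonnegative. Keep those with $k=j+1$, and put $g_j=x_{j+1}-x_j$. By Cauchy–Schwarz and (17),

$$\mathbb E\sum_{j=1}^{n-1}|g_j-\tilde g_j|\le C\sqrt n\,\log^4n=o(n). \tag{20}$$

Let $\Phi$ be a bounded Lipschitz function of $2l+1$ consecutive gaps. By stationarity, its Palm expectation is

$$\frac1n\,\mathbb E\sum_{x_j\in[0,n)}\Phi(g_{j-l},\dots,g_{j+l}).$$

By Lemma 11, summing over $1\le j\le n$ instead changes this by $o(1)$. So (20) shows that the two solutions have the same Palm law. They are stationary, a.s. nonempty and of intensity one, so Palm inversion shows that the point processes have the same law. By (18), so do $s$ and $\tilde s$. ∎

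## 8. Proofs of the classification theorems

**Proof of Theorem 3.** Sections 5–7 prove everything except existence for $Q=-\pi^2$ and $Q=z$. The polynomials of the two families in (3) converge to $-\pi^2$ and to $z$. By (7), both families are tight and all moments of $K$ are bounded. So the loop equations pass to every limit point. By uniqueness, both families converge, and their limits are the required solutions. ∎

**Proof of Theorem 1.** Elementary states are Gibbs by Proposition 10, and mixtures of Gibbs states are Gibbs. The converse follows from Proposition 9 and Theorem 3.

The type and parameters of an elementary state are a.s. a measurable function of $s$. For finitely many particles they are read off from (2). Otherwise they are read off from the asymptotics (16) or (17). So the mixing measure is unique and the elementary states are extremal.

Finally, condition an elementary state on a tail event of positive probability. The result is a Gibbs state with the same almost sure parameters, so it is the same state. The event therefore has probability one. ∎

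**Proof of Corollary 2.** Suppose that (1) converges to a positive finite limit at three points of $I$. The second divided difference of $\log|1-t/u|$ at these points equals $-\frac12(u-\xi_u)^{-2}$ for some $\xi_u\in I$. Hence $\sum_{u\notin I}u^{-2}<\infty$. Convergence of (1) at a nonzero point then shows that $\sum_{u\notin I,|u|\le M}1/u$ converges.

So $s(z)=\lim_M\sum_{|u|\le M}(u-z)^{-1}$ belongs to $\mathcal H$, has $c=0$, and is determined by its particles. Moreover $\omega\propto|\zeta_h|^\beta$. Thus the DLR equations give the Gibbs property on symmetric intervals, and further conditioning gives it on all intervals.

Apply Theorem 1. Gauss components are excluded because $c=0$. Airy components are excluded because $\sum1/t_k=\infty$. The only possible constant is $0$. Conversely, mixtures of $\mathrm{Sine}_\beta(\rho)$ are solutions by (18) and Theorem 1. ∎

## 9. Universality

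### 9.1 Proof of Theorem 4

After an affine change of variables, $\lambda_0=0$ and the hypotheses hold on $[-1,1]$. Put

$$v_N=V_N'(0),\qquad S(z)=v_N+\int\frac{L_N(d\lambda)}{\lambda-z},\qquad s_N(z)=S(z/N).$$

Then $s_N\in\mathcal H$, and its particles are the $N\lambda_j$.

Take $\phi\in C_c^\infty(-1,1)$ with $0\le\phi\le1$ and $\phi=1$ on $[-\frac12,\frac12]$. Put $g(\lambda)=(1-\phi(\lambda))/(\lambda-z)$. Integration by parts along the field $\phi(\lambda)/(\lambda-z)$ gives

$$\mathbb E\Big[\Big(S(z)^2+\frac\kappa NS'(z)-R_N(z)\Big)F\Big]=\frac2{\beta N^2}\,\mathbb E\sum_j\frac{\phi(\lambda_j)}{\lambda_j-z}\partial_{\lambda_j}F, \tag{21}$$

where the random term $R_N$ is

$$\begin{aligned}R_N(z)={}&v_N^2+\int\Big(2v_Ng-\frac\kappa Ng'\Big)dL_N-\iint\frac{g(\lambda)-g(\lambda')}{\lambda-\lambda'}\,dL_N\,dL_N\\&-2\int\frac{\phi(\lambda)(V_N'(\lambda)-v_N)}{\lambda-z}\,dL_N .\end{aligned}$$

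For $|\operatorname{Re}z|\le\frac14$, the first line is uniformly bounded.

**Step 1: moments.** Let $M_p=\sup_{1/N\le\eta\le1}\|S(\mathrm i\eta)\|_p$, which is finite. We have $L_N([-\eta,\eta])\le2\eta\operatorname{Im}S(\mathrm i\eta)$. A dyadic decomposition therefore gives, for $1/N\le\delta\le1$,

$$\Big\|\int_{|\lambda|\le\delta}\frac{\vartheta(|\lambda|)}{|\lambda|+1/N}\,dL_N\Big\|_p\le CM_p\int_0^{2\delta}\frac{\vartheta(t)}t\,dt . \tag{22}$$

So $\|R_N(\mathrm i\eta)\|_p\le C(1+M_p)$ for $1/N\le\eta\le1$.

In (21) take $z=\mathrm i\eta$ and $F=S^{p/2-2}\bar S^{p/2}$, with $p\ge4$ even. Using (4) and $N\eta\ge1$, we get

$$\mathbb E|S|^p\le\mathbb E\big[(|R_N|+|\kappa||S|+2p/\beta)\,|S|^{p-2}\big].$$

Hence $M_p^2\le C(M_p+p)$, so $M_p\le C\sqrt p$ uniformly in $N$. In particular, $(s_N)$ is tight and $\sup_N\mathbb Ee^{t|s_N(\mathrm i)|}<\infty$ for every $t$.

**Step 2: the limit.** Step 1 implies $\sigma([-\eta,\eta])\le C\eta$. For $z\in\mathrm i[0,1]$, define $R(z)$ like $R_N(z)$, with $L_N$, $V_N'$, $v_N$ replaced by their limits $\sigma$, $V'$, $v$, and without the term $\kappa/N$. By the Dini condition, $R$ is well defined and continuous at $0$. Put $Q=R(0)\in\mathbb R$.

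Split the last integral in $R_N$ with a continuous cutoff at scale $\delta$. The outer part converges because $L_N\to\sigma$. The inner part is small by (22). Consequently, in $L^2$,

$$R_N(\mathrm i\eta)\to R(\mathrm i\eta)\quad(0<\eta\le1),\qquad R_N(z/N)\to Q\quad(z\notin\mathbb R).$$

The first limit and (21) with $F=1$ give

$$\Big(v+\int\frac{\sigma(d\lambda)}{\lambda-\mathrm i\eta}\Big)^2=R(\mathrm i\eta).$$

Letting $\eta\downarrow0$ shows that $\rho$ exists and that $\pi\rho=\sqrt{\max(-Q,0)}$.

Now apply (21) at the point $z/N$, with $F\in\mathcal A$ evaluated at $s_N$. Removing the cutoff $\phi$ changes the right side by $O(N^{-2})$. So every limit point of $s_N$ solves $\mathrm L(Q)$. By Theorem 3, its particles form $\mathrm{Sine}_\beta(\rho)$.

**Step 3: correlation functions.** By (6), the $n$-point correlation function of a Gibbs state is $\mathbb EG_x(s)$, where

$$G_x(s)=\sum_{y\in U,\ y\subset\gamma_s}\frac{W_{s-s_y}(x)}{Z_{s-s_y}} .$$

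On a fixed bounded interval, the conditional density for $s_N$ is proportional to $W_h(x)\prod_je^{-\beta\psi_N(x_j)}$. Here $\psi_N(t)=N(V_N(t/N)-V_N(0))-v_Nt$ tends to $0$ locally uniformly. The proof of (6) therefore shows that the correlation function of $s_N$ is $(1+o(1))\mathbb EG_x(s_N)$, locally uniformly in $x$.

By Lemma 6, $G_x(s)\le Ce^{CK}$ for bounded $x$. Also, $G$ is jointly continuous in $(x,s)$ wherever $\gamma_s$ is simple and avoids $\{0,1\}$. Step 1 supplies uniform integrability. Hence $\mathbb EG_{x_N}(s_N)$ converges to the correlation function of $\mathrm{Sine}_\beta(\rho)$ at $x$ whenever $x_N\to x$. This is locally uniform convergence. ∎

### 9.2 Proof of Corollary 5

In the variable $\lambda=x/R\in(-1,1)$, the potential is the convex function

$$V_R(\lambda)=-\frac1N\sum_{|u_k|\ge R}\log(1-R\lambda/u_k),$$

summed symmetrically. By the hypotheses, locally uniformly in the unit disc,

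$$V_R'(\lambda)=\frac RN\sum_{|u_k|\ge R}\frac1{u_k}+\frac1N\sum_{|u_k|\ge R}\frac{\lambda}{\frac{u_k}R(\frac{u_k}R-\lambda)}\longrightarrow\frac12\log\frac{1+\lambda}{1-\lambda}.$$

This gives the local hypotheses of Theorem 4 at $0$, with $\vartheta(t)=Ct$.

It remains to find the limit of $L_N$. Let $\sigma$ be uniform on $[-1,1]$, and put

$$V(\lambda)=1+\int\log|\lambda-t|\,\sigma(dt)+\operatorname{dist}(\lambda,[-1,1])^2 .$$

Then $V_R\to V$ locally uniformly on $(-1,1)$. By convexity, $V_R\ge V-o(1)$ uniformly there. The measure $\sigma$ is the unique minimizer of

$$\mathcal I(\mu)=\beta\int V\,d\mu-\frac\beta2\iint\log|t-t'|\,d\mu\,d\mu .$$

By the large deviation principle [AGZ, §2.6.1], the ensemble with potential $V$ has partition function $e^{-N^2\mathcal I(\sigma)+o(N^2)}$. Its empirical measure leaves any given neighbourhood of $\sigma$ with probability at most $e^{-\delta N^2}$, for some $\delta>0$ and all large $N$.

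Jensen's inequality, with independent uniform points on $[-1+\epsilon,1-\epsilon]$ and then $\epsilon\downarrow0$, bounds the partition function of $V_R$ below by $e^{-N^2\mathcal I(\sigma)-o(N^2)}$. So the $V_R$-ensemble has density at most $e^{o(N^2)}$ with respect to the $V$-ensemble, and $L_N\to\sigma$ in probability.

Theorem 4 applies with $\rho=1/2$. Since $N/R\to2$, the corollary follows. ∎

## References

[A] T. Assiotis, *Uniqueness for DLR equations of* $\mathsf{Sine}_\beta$, arXiv:2609.06832.

[AGZ] G. Anderson, A. Guionnet, O. Zeitouni, *An Introduction to Random Matrices*, Cambridge, 2010.

[AS] T. Assiotis, K. Suzuki, $\mathsf{Sine}_\beta$ *is tail trivial*, arXiv:2610.10849.

[BEY] P. Bourgade, L. Erdős, H.-T. Yau, arXiv:1104.2272, 1201.2283 and 1306.5728.

[BFG] F. Bekerman, A. Figalli, A. Guionnet, *Transport maps for β-matrix models and universality*, Comm. Math. Phys. 338 (2015).

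[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

[BMP] P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, Comm. Math. Phys. 390 (2022).

[CL] S. Chabredier, T. Leblé, *DLR variational principle for the one-dimensional log-gas and another proof of existence of Sine-beta*, arXiv:2611.19271.

[DHLM] D. Dereudre, A. Hardy, T. Leblé, M. Maïda, *DLR equations and rigidity for the Sine-beta process*, Comm. Pure Appl. Math. 74 (2021).

[EHL] M. Erbar, M. Huesmann, T. Leblé, *The one-dimensional log-gas free energy has a unique minimizer*, Comm. Pure Appl. Math. 74 (2021).

[FP] J. Fröhlich, C. Pfister, *On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems*, Comm. Math. Phys. 81 (1981).

[FS] T. Funaki, H. Spohn, *Motion by mean curvature from the Ginzburg–Landau ∇φ interface model*, Comm. Math. Phys. 185 (1997).

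[KM] A. Kuijlaars, E. Miña-Díaz, *Universality for conditional measures of the sine point process*, arXiv:1703.02349.

[KR] S. Karlin, Y. Rinott, *Classes of orderings of measures and related correlation inequalities I*, J. Multivariate Anal. 10 (1980).

[LL] E. Levin, D. Lubinsky, *Universality limits in the bulk for varying measures*, Adv. Math. 219 (2008).

[LSY] B. Landon, P. Sosoe, H.-T. Yau, *Fixed energy universality of Dyson Brownian motion*, Adv. Math. 346 (2019).

[RRV] J. Ramírez, B. Rider, B. Virág, *Beta ensembles, stochastic Airy spectrum, and a diffusion*, J. Amer. Math. Soc. 24 (2011).

[Sh] M. Shcherbina, *Change of variables as a method to study general β-models: bulk universality*, arXiv:1310.7835.

[VV] B. Valkó, B. Virág, *Continuum limits of random matrices and the Brownian carousel*, Invent. Math. 177 (2009).
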